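\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\cP{\mathcal{P}}
\def\cK{\mathcal{K}}
\def\cI{\mathcal{I}}
\def\cT{\mathcal{T}}
\def\sA{\mathsf{A}}
\def\sN{\mathsf{N}}
\def\mf{\mathfrak}
\def\ve{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Kak}{Kak}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title{The Kakutani invariant of homogeneous flows}
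\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute M.~Ratner's Kakutani invariant for every ergodic homogeneous flow of zero entropy on $G/\Gamma$, where $G$ is any connected Lie group and $\Gamma$ is any lattice. We characterize the standard flows by a condition on the Lie algebra. For all the others, the invariant is the slow entropy minus the size ($1$, $2$ or $3$) of the Jordan block of $\ad_U$ which ends at the generator $U$, and we find the covering numbers up to a constant factor. In particular, the formula known for unipotent flows on compact semisimple quotients holds for all lattices, and a flow and its time-one map can have different invariants.
\end{abstract}

\section{Introduction}

Measure preserving systems can be compared at several levels of precision. Isomorphism is too fine to allow a general classification \cite{FRW}, and orbit equivalence is so coarse that it identifies all aperiodic ergodic systems \cite{Dye}. In between lies the relation of S.~Kakutani \cite{Kak}: two ergodic flows are \emph{Kakutani equivalent} if one is isomorphic to an $L^1$ time change of the other. Flows equivalent to an irrational linear flow on $\T^2$ are called \emph{standard}, or loosely Kronecker. Their theory is due to J.~Feldman \cite{Feld}, A.~Katok \cite{Kat}, and D.~Ornstein, D.~Rudolph and B.~Weiss \cite{ORW}.

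M.~Ratner showed that the horocycle flow $(h_t)$ is standard \cite{Ra78} and that its cartesian square is not \cite{Ra79}. To separate the higher powers she introduced a numerical invariant $e((T_t),\log)$ \cite{Ra81}, and she later proposed its study for unipotent flows \cite{RaICM}. For semisimple linear groups this was carried out by A.~Kanigowski, K.~Vinhage and D.~Wei \cite{KVW}. They proved that the unipotent flow $(\phi_t)$ generated by $U$ satisfies
\begin{equation}\label{eq:KVW}
GR(U)-4\le e((\phi_t),\log)\le GR(U)-3,
\end{equation}
where $GR(U)$ is its slow entropy, and that the upper bound is attained for cocompact lattices.

E.~Lindenstrauss and D.~Wei \cite{LW} then showed that, for semisimple groups without compact factors, Kakutani equivalent non-standard unipotent flows are isomorphic. H.-H.~Nguyen and D.~Wei \cite{NW} recently extended this to real algebraic groups, provided that $U$ belongs to an $\mf{sl}(2,\R)$-triple. They deduced, without computing the invariant, that such a flow is standard exactly when the triple spans an ideal. In all of these works the triple supplies a renormalizing flow. It need not exist outside the semisimple unipotent case, even on the space of affine lattices in the plane.

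In this paper we compute the invariant with no assumption on the group, on the lattice, or on the existence of a triple. We treat all ergodic homogeneous flows of zero entropy. The number $3$ in \eqref{eq:KVW} turns out to be one of three possible corrections.

The proof keeps the architecture of \cite{KVW}, which goes back to \cite{Ra79,Ra81}. Matched times are sorted by how long the two orbits take to split, and short splitting times are shown to be rare by renormalizing and counting lattice points. From \cite{LW} we borrow the control of conjugates of a lattice element by a Remez type inequality in a linear representation, and the use of the normal core of the normalizer of the triple. We add three things. First, the count over scales is arranged to lose no power of the time $R$, for a matching given at the single scale $R$. Second, this count takes place in a linear quotient of $G$, where a Liouville inequality makes up for a missing triple. Third, the quotient is used only to identify the matching function, which is close to a M\"obius function. Once it is known, the rest of $G$ can be treated as for the Hamming metric, in the spirit of \cite{KVWslow}.

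\subsection{Statement of Main Results}

Throughout, $G$ is a connected Lie group with $\dim G\ge2$, $\mf g$ is its Lie algebra, $\Gamma$ is a lattice, and $\mu$ is the Haar probability measure on $G/\Gamma$. For $U\in\mf g$ put $u_t=\exp(tU)$ and $\phi_t(x)=u_tx$. We assume that $U$ is \emph{quasi-unipotent}, meaning that the spectrum of $\ad_U$ lies in $i\R$. This is the condition for $(\phi_t)$ to have zero entropy. If the Jordan blocks of $\ad_U$ over $\C$ have sizes $m_1+1,\dots,m_n+1$, set
\[
GR(U)=\frac12\sum_{i=1}^n m_i(m_i+1),\qquad
\ell(U)=\begin{cases}
3&\text{if $U$ belongs to an $\mf{sl}(2,\R)$-triple in $\mf g$},\\
2&\text{if it does not, but }U\in[U,\mf g],\\
1&\text{if }U\notin[U,\mf g].
\end{cases}
\]
The number $GR(U)$ is the slow entropy of the flow \cite{KVWslow}, and $\ell(U)$ is the size of the Jordan block which ends at $U$ (Lemma \ref{lem:chain}).

Fix a Levi subalgebra $\mf s\subset\mf g$, and let $E\in\mf s$ be the nilpotent part of the $\mf s$-component of $U$. We compute $GR(E)$ in $\mf g$. It does not depend on $\mf s$, since Levi subalgebras are conjugate. The covering numbers $K_R(\ve,\cP)$ are recalled in Definition \ref{def:inv}.

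\begin{theorem}\label{main}
Let $U$ be quasi-unipotent, and suppose that $(\phi_t)$ is ergodic on $G/\Gamma$.
\begin{enumerate}[(i)]
\item If $GR(E)\le3$, then $(\phi_t)$ is standard.
\item If $GR(E)>3$, then
\[
e((\phi_t),\log)=\kappa:=GR(U)-\ell(U)\ge1 .
\]
More precisely, $\limsup_{R\to\infty}R^{-\kappa}K_R(\ve,\cP)<\infty$ for every finite measurable partition $\cP$ and every $\ve>0$. There is also a partition $\cP$ such that $\liminf_{R\to\infty}R^{-\kappa}K_R(\ve,\cP)>0$ for all $\ve\le1/10$.
\end{enumerate}
\end{theorem}

If $G$ is semisimple and $U$ is nilpotent, then $E=U$ and $\ell(U)=3$ by the Jacobson--Morozov theorem. This closes the gap in \eqref{eq:KVW}, with the expected value (cf.\ the introduction of \cite{LW}).

\begin{corollary}
An ergodic unipotent flow on a finite volume quotient of a semisimple group has $e((\phi_t),\log)=GR(U)-3$.
\end{corollary}

Together with Lemma \ref{lem:GR}, the theorem gives the following extension of the classifications in \cite{KVW} and \cite{NW}.

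\begin{corollary}
An ergodic quasi-unipotent flow is standard if and only if $E=0$ or $E$ lies in an ideal of $\mf g$ isomorphic to $\mf{sl}(2,\R)$.
\end{corollary}

The suspension of $\phi_1$ is isomorphic to the flow generated by $(U,1)$ on $(G\times\R)/(\Gamma\times\Z)$. This generator has the same $GR$ and the same $E$ as $U$, but it has $\ell=1$.

\begin{corollary}
If $\phi_1$ is ergodic and $GR(E)>3$, then the suspension of $\phi_1$ has Kakutani invariant $GR(U)-1$. Hence, if $\ell(U)\ge2$, the flow is not Kakutani equivalent to the suspension of its own time-one map.
\end{corollary}

Here are some examples. In each of them $\Gamma$ is the group of integer points, $\mathbf n$ is the elementary matrix with a $1$ in position $(1,2)$, and ergodicity follows from the Mautner phenomenon.
\begin{center}
\begin{tabular}{|l|l|c|c|c|}
\hline
$G$&$U$&$GR(U)$&$\ell(U)$&$e((\phi_t),\log)$\\ \hline
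$SL(2,\R)\ltimes(\R^2)^k$&$(\mathbf n,0)$&$3+k$&$3$&$k$\\
$SL(3,\R)\ltimes\R^3$&$(\mathbf n,e_3)$&$8$&$2$&$6$\\
$SL(2,\R)\ltimes\R^2$&$(\mathbf n,e_2)$&$6$&$1$&$5$\\
$SL(2,\R)^2$&$(\mathbf n,\mathbf n)$&$6$&$3$&$3$\\
$SL(2,\R)^2\times\R$&$(\mathbf n,\mathbf n,1)$&$6$&$1$&$5$\\ \hline
\end{tabular}
\end{center}
The first row shows that every positive integer occurs. The third is the flow given in \cite{NW} as an example outside the class treated there. The last two show that taking the product with a circle rotation can change the invariant.

We do not classify the non-standard flows up to Kakutani equivalence. In view of \cite{LW,NW}, we ask:

\medskip\noindent\textbf{Question.} Are two Kakutani equivalent non-standard quasi-unipotent flows isomorphic after a linear change of time, also when $\ell(U)\le2$?

\subsection{A Reader's Guide}

Sections \ref{sec:kak} and \ref{sec:hom} collect background and state the properties of the linear quotient (Proposition \ref{prop:model}). Section \ref{sec:defs} defines Kakutani--Bowen balls and splitting times, and Section \ref{sec:div} contains the divergence estimates. In Section \ref{sec:main} we reduce Theorem \ref{main}(ii) to two statements, which are proved in Section \ref{sec:tech}. Section \ref{sec:lat} constructs the linear quotient and proves Theorem \ref{main}(i). A reader interested only in semisimple groups and nilpotent $U$ may skip Section \ref{sec:lat} and Case II of Section \ref{sec:noreturn}, taking $\rho=\bar\rho$ and quoting Theorem \ref{thm:KVW} for part (i).

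\section{Preliminaries on Kakutani Equivalence}\label{sec:kak}

Let $(T_t)$ be an ergodic flow on a probability space, and let $\cP$ be a finite measurable partition. We write $|A|$ for the Lebesgue measure of $A\subset\R$.

\begin{definition}[\cite{Ra81}]\label{def:inv}
An \emph{$(\ve,\cP)$-matching} of $x$ and $y$ on $[0,R]$ is an increasing absolutely continuous bijection $h:A\to A'$ between subsets of $[0,R]$ of measure greater than $(1-\ve)R$, such that for every $t\in A$ we have $|h'(t)-1|<\ve$ and the points $T_tx$, $T_{h(t)}y$ lie in the same atom of $\cP$. The ball $B_R(x,\ve,\cP)$ consists of those $y$ which admit an $(\ve',\cP)$-matching with $x$ for some $\ve'<\ve$. Let $K_R(\ve,\cP)$ be the least number of such balls whose union has measure greater than $1-\ve$. The \emph{Kakutani invariant} is
\[
e((T_t),\log)=\sup_{\cP}\ \limsup_{\ve\to0}\ \liminf_{R\to\infty}\frac{\log K_R(\ve,\cP)}{\log R}.
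\]
\end{definition}

By \cite{Ra81}, this number is preserved by Kakutani equivalence and vanishes for standard flows. The next two theorems are needed only for Theorem \ref{main}(i). An extension is called \emph{distal} if it is a countable tower of isometric extensions and inverse limits.

\begin{theorem}[\cite{Kat,ORW}]\label{thm:closure}
An aperiodic factor of a standard flow is standard. An aperiodic ergodic flow which is a distal extension of a standard flow, or of a point, is standard.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{KVW}}]\label{thm:KVW}
An ergodic unipotent flow with $GR(U)=3$ on a finite volume quotient of a semisimple linear group is standard.
\end{theorem}

\section{Preliminaries on Homogeneous Spaces}\label{sec:hom}

From now on $(\phi_t)$ is ergodic and, without loss of generality, $G$ is simply connected. We use a right invariant Riemannian metric on $G$ and the induced metric on $G/\Gamma$. The Haar measure $m_G$ which induces $\mu$ is bi-invariant. For measurable $\Omega\subset G$ we have $\mu(\Omega x)\le m_G(\Omega)$, with equality if $g\mapsto gx$ is injective on $\Omega$. Our convention is $\Ad(g)Y=gYg^{-1}$.

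\subsection{Lattices}

Let $S$ be the Levi subgroup with Lie algebra $\mf s$, and let $N$ be the nilradical, so that $G/N\cong S\times\R^k$. If $E\ne0$, complete it to a triple $\{E,H,F\}\subset\mf s$, and let $\mf e$ be the span of this triple. Let $\mf j$ be the ideal of $\mf s$ generated by $E$, and $J\subset S$ the corresponding subgroup.

Let $\bar{\mf g}\supset\mf j$ be the sum of the noncompact simple ideals of $\mf s$, regarded as a quotient of $\mf g$. Denote by $\bar\rho$ the adjoint action of $G$ on $\bar{\mf g}$, and by $\bar G,\bar J,\bar\Gamma$ the images of $G,J,\Gamma$. Finally, write $G=G_c\times G'$, where $G_c$ is the largest compact connected semisimple normal subgroup. The projection $\Gamma'$ of $\Gamma$ to $G'$ is a lattice, and passing to $G'$ changes neither $E$ nor $GR(E)$.

\begin{theorem}\label{thm:lattices}
\begin{enumerate}[(a)]
\item $\bar\Gamma$ is a lattice in $\bar G$ (\cite[Lemma 2.1]{GS} and \cite[Chapter V]{Rag}).
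\item If $G_c$ is trivial, then $\Gamma\cap N$ is a lattice in $N$ (\cite{Mos}, see also \cite{Geng}). Hence $\Gamma$ meets each term of the lower central series of $N$ in a lattice \cite[Chapter II]{Rag}.
\item (Borel density, \cite{Dani}.) For every finite dimensional representation $\pi$ of $G$, the Zariski closure of $\pi(\Gamma)$ contains $\pi(J)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:dense}
The closure of $JN\Gamma$ contains $S$. Consequently $\bar J\bar\Gamma$ is dense in $\bar G$, and no nontrivial element of $\bar\Gamma$ centralizes $\mf j$.
\end{lemma}
\begin{proof}
Let $D$ be this closure. On the Lie algebra of $G/JN\cong(S/J)\times\R^k$ the operator $\ad_U$ is semisimple with imaginary spectrum. So $G/JN$ has a right invariant metric preserved by left translation by $u_t$, and the flow on $G/D$ is isometric. It is also ergodic for a finite $G$-invariant measure. Its closure in the isometry group is therefore a torus acting simply transitively. We identify $G/D$ with this torus, so that the flow is minimal and linear and the measure is Lebesgue.

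Choose a Cartan subalgebra of $(\mf s/\mf j)_\C$ containing the semisimple component of $U$, and let $Y_+,Y_-$ be root vectors for two opposite roots. They are eigenvectors of $\ad_U$ with opposite eigenvalues. So they act on the torus by vector fields $\chi\partial_+$ and $\chi^{-1}\partial_-$, where $\chi$ is a character and $\partial_\pm$ are constant complex vector fields. Both fields are divergence free. Hence $\partial_\pm\chi=0$, and the two fields commute. Thus all coroots act trivially. They generate $(\mf s/\mf j)_\C$ as an ideal, so $S$ acts trivially on $G/D$, and $S\subset D$.

Applying $\bar\rho$ gives the density of $\bar J\bar\Gamma$. The centralizer of $\mf j$ in $\bar\Gamma$ is discrete and is normalized by $\bar J\bar\Gamma$, hence by $\bar G$. It is therefore central in the adjoint group $\bar G$, and so trivial.
\end{proof}

\subsection{The chain of the generator}

Let $U\neq0$ be an element of a finite dimensional real Lie algebra $\mf g$, and let $\ell=\ell(U)$. A \emph{chain subalgebra} $\mf h$ for $U$ is $\R U$ if $\ell=1$, the span of $U$ and an element $X$ with $[X,U]=2U$ if $\ell=2$, and the span of a triple $\{U,X,V\}$ if $\ell=3$. Morozov's lemma \cite[Chapter III, \S11]{Jac} holds in any such Lie algebra. It says that if $[X,U]=2U$ and $X\in[U,\mf g]$, then $U$ and $X$ belong to a triple. Thus $\ell=3$ if and only if $U\in\ad_U^2\mf g$.

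\begin{lemma}\label{lem:chain}
Every chain subalgebra $\mf h$ has an $\ad_U$-invariant complement $\mf w$.
\end{lemma}
\begin{proof}
For $\ell=3$ use complete reducibility. For $\ell\le2$ we have $U\notin\ad_U^\ell\mf g$. Take a functional $\xi$ which vanishes on $\ad_U^\ell\mf g$ and has $\xi(U)=1$, and put $\mf w=\bigcap_{0\le i<\ell}\ker(\xi\circ\ad_U^i)$.
\end{proof}

\begin{lemma}\label{lem:GR}
We have $GR(U)\ge GR(E)$. Moreover, $GR(E)\le3$ if and only if $E=0$ or $\mf e$ is an ideal of $\mf g$.
\end{lemma}
\begin{proof}
If $\sN$ is the nilpotent part of $\ad_U$, then $GR(U)=\sum_{k\ge1}\rank\sN^k$. Take a maximal chain of ideals of $\mf g$. Each successive quotient is irreducible, so the radical acts on it by semisimple operators commuting with $\mf g$, and $\sN$ acts on it as $E$. Passing to the associated graded space does not increase ranks and does not change the $\mf s$-module. This proves the inequality. If $E\ne0$, then $\mf e$ contributes $3$ to $GR(E)$. An invariant complement contributes nothing exactly when $\mf e$ acts trivially on it, that is, when $\mf e$ is an ideal.
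\end{proof}

In particular, $\kappa\ge1$ whenever $GR(E)>3$.

\subsection{A linear quotient}

Let $\rho:G\to GL(n,\R)$ be a representation which has $\bar\rho$ as a direct summand, and suppose that $\rho(U)$ has imaginary spectrum. Let $\hat G$ be the group of real points of the Zariski closure of $\rho(G)$, with Lie algebra $\hat{\mf g}$. Recall that $[\hat{\mf g},\hat{\mf g}]\subset\rho(\mf g)$. The Jordan decomposition in $\hat G$ reads
\[
\rho(u_t)=n_tk_t,\qquad n_t=\exp(t\hat U),
\]
where $\hat U$ is nilpotent and $(k_t)$ is dense in a compact torus $T$ commuting with $\hat U$. We use a $T$-invariant Euclidean norm on $\R^n$ and the operator norm on matrices.

A bar denotes the $\bar\rho$-block of an element of $\hat G$ or $\hat{\mf g}$. We identify the Lie algebra of $\bar G$ with $\bar{\mf g}$, so that the block of $\hat U$ is $E$. Let $\hat{\mf j}$ be the span of $\Ad(\rho(G))\hat U$. This is the ideal of $\hat{\mf g}$ generated by $\hat U$.

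\begin{proposition}\label{prop:model}
If $GR(E)>3$, then $\rho$ can be chosen so that the following hold.
\begin{enumerate}[(a)]
\item $\rho(\Gamma)$ is discrete, and no nontrivial element of it centralizes $\hat{\mf j}$.
\item $\dim\hat{\mf j}>3$.
\item If $\hat U$ belongs to no triple in $\hat{\mf g}$, then $\mf e=\mf j$, and there is $C>0$ such that every $\gamma\in\rho(\Gamma)\setminus\{1\}$ with $\bar\gamma=1$ satisfies
\begin{equation}\label{eq:liouville}
\big\|(\Ad\gamma-1)|_{\hat{\mf j}}\big\|\ge C^{-1}\|\gamma\|^{-C}.
\end{equation}
\end{enumerate}
\end{proposition}

The proof is in Section \ref{sec:model}. In Sections \ref{sec:defs}--\ref{sec:tech} we assume that $GR(E)>3$ and fix such a $\rho$. For $x=g\Gamma$ we write $\Gamma_x=\rho(g\Gamma g^{-1})$.

\section{Balls and splitting times}\label{sec:defs}

\subsection{Kakutani--Bowen balls}

Fix $\mf g=\mf h\oplus\mf w$ as in Lemma \ref{lem:chain}, and let $\mf m=\R^{\ell-1}\oplus\mf w$. We write points of $\mf m$ as $z=(\alpha,\beta,Y)$, where $\alpha=0$ if $\ell\le2$, and also $\beta=0$ if $\ell=1$. For $\beta>-1$ put
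\begin{gather*}
\Phi(z)=\exp\big(\alpha(1+\beta)V\big)\exp\big(-\log(1+\beta)X\big)\exp(Y),\\
\sA_tz=(\alpha,\ \beta-t\alpha,\ \Ad(u_t)Y),\qquad
\psi_z(t)=\frac{t}{(1+\beta)(1+\beta-t\alpha)} .
\end{gather*}
In these coordinates the motion transverse to the orbits is linear.

\begin{lemma}\label{lem:linear}
If $1+\beta>0$ and $1+\beta-t\alpha>0$, then
\[
u_{\psi_z(t)}\Phi(z)u_{-t}=\Phi(\sA_tz),\qquad \psi_z'(t)=(1+\beta-t\alpha)^{-2}.
\]
\end{lemma}
\begin{proof}
Since $\exp(Y)u_{-t}=u_{-t}\exp(\Ad(u_t)Y)$, we may assume that $Y=0$. In $SL(2,\R)$, with $b=1+\beta$ and $s=\psi_z(t)$, the identity reads
\[
\begin{pmatrix}1&s\\0&1\end{pmatrix}
\begin{pmatrix}b^{-1}&0\\ \alpha&b\end{pmatrix}
\begin{pmatrix}1&-t\\0&1\end{pmatrix}
=\begin{pmatrix}(b-t\alpha)^{-1}&0\\ \alpha&b-t\alpha\end{pmatrix}.
\]
By continuity in $t$ it holds in the universal cover, and hence in $G$. The cases $\ell\le2$ are the same computation in the upper triangular and unipotent subgroups.
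\end{proof}

Put $\|z\|^2=\alpha^2+\beta^2+\|Y\|^2$, using a Euclidean norm on $\mf w$ preserved by the flow of the semisimple part of $\ad_U$. Then $\|\sA_tz\|=\|e^{t\sN}z\|$ for a nilpotent operator $\sN$ on $\mf m$. In particular, $\|\sA_tz\|^2$ is a polynomial in $t$ of bounded degree.

Fix $r_0<1/2$ such that $(c,z)\mapsto u_c\Phi(z)$ is a bi-Lipschitz chart on $\{|c|\le r_0,\ \|z\|\le r_0\}$. Its Jacobian with respect to $m_G$ does not depend on $c$. It is therefore bounded above and below on $\R\times\{\|z\|\le r_0\}$. The following is a coordinate version of the balls of \cite{KVW}.

\begin{definition}
The \emph{Kakutani--Bowen ball} is
\[
\Kak(R,r)=\{z\in\mf m:\ \|\sA_tz\|\le r\text{ for all }|t|\le R\}.
\]
\end{definition}

\begin{lemma}\label{lem:vol}
For fixed $r>0$ and all $R\ge1$, the volume of $\Kak(R,r)$ is comparable to $R^{-\kappa-1}$.
\end{lemma}
\begin{proof}
The quantity $\sup_{|t|\le R}\|e^{t\sN}z\|$ is comparable to $\max_kR^k\|\sN^kz\|$. So in a Jordan basis for $\sN$ the ball is comparable to a box, and a block of size $m+1$ contributes sides $1,R^{-1},\dots,R^{-m}$. The blocks of $\sN$ have the same sizes as those of $\ad_U$, except that one block of size $\ell$ is replaced by one of size $\ell-1$. The total exponent is thus $GR(U)-(\ell-1)=\kappa+1$.
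\end{proof}

\subsection{Splitting times}

We now make the same construction in $\hat G$. Let $\hat\ell=\ell(\hat U)$, computed in $\hat{\mf g}$, and let $\mf t=\Lie(T)$.

\begin{lemma}
There are a chain subalgebra $\hat{\mf h}$ for $\hat U$, centralized by $T$, and an $\ad_{\hat U}$-invariant subspace $\hat{\mf w}$ such that $\hat{\mf g}=\mf t\oplus\hat{\mf h}\oplus\hat{\mf w}$.
\end{lemma}
\begin{proof}
Averaging over $T$ shows that $\ell(\hat U)$ has the same value in the centralizer of $T$, so we can choose $\hat{\mf h}$ there. The trace form is negative definite on $\mf t$, so $\hat{\mf g}=\mf t\oplus\mf t^\perp$. The space $\mf t^\perp$ contains $\hat U$, $[\hat U,\hat{\mf g}]$ and $[\hat{\mf h},\hat{\mf h}]$. If $\hat\ell=2$, replace the second generator $\hat X$ of $\hat{\mf h}$ by its component in $\mf t^\perp$. Then $\hat{\mf h}\subset\mf t^\perp$ in all cases. Intersect the complement from Lemma \ref{lem:chain} with $\mf t^\perp$.
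\end{proof}

Define $\hat\Phi$, $\hat\sA_t$ and $\psi_z$ as before, from $\hat U$, $\hat{\mf h}$ and $\hat{\mf w}$. Lemma \ref{lem:linear} holds for them with $n_t$ in place of $u_t$. The group $Q=T\{n_t\}\cong T\times\R$ is closed. So there is $r_1<1/2$ such that $(q,z)\mapsto q\hat\Phi(z)$ is a diffeomorphism from $Q\times\{\|z\|<r_1\}$ onto an open subset of $\hat G$. Let $B=\{g\in\hat G:\|g-1\|<r_2\}$, with $r_2$ so small that every $g\in B$ can be written as
\begin{equation}\label{eq:coords}
g=kn_c\hat\Phi(z),\qquad k\in T,\qquad |c|+\|z\|\le C\|g-1\|<r_1/2 .
\end{equation}

\begin{definition}
For $g\in\hat G$ let $\cI(g)=\{t\in\R:\ gn_{-t}\in QB\}$. The \emph{splitting time} of $g$ is $\Sp(g)=\dist(0,\R\setminus\cI(g))\in[0,\infty]$.
\end{definition}

\begin{lemma}\label{lem:split}
\begin{enumerate}[(a)]
\item The set $\cI(g)$ is open and has at most $d$ boundary points, where the integer $d\ge1$ does not depend on $g$.
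\item $\cI\big(\rho(u_s)g\rho(u_{-t})\big)=\cI(g)-t$ for all $s,t$.
\item $\Sp(g)\to\infty$ as $g\to1$.
\item If $g\in B$ is as in \eqref{eq:coords} and $\Sp(g)\ge L$, then $\|\hat\sA_tz\|\le r_1/2$ for $|t|\le L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compact linear groups are algebraic, so $\{(g,t):t\in\cI(g)\}$ is semialgebraic. The fibers of a semialgebraic set have a bounded number of components, which gives (a). Part (b) holds because $B$ is invariant under conjugation by $T$, so that $QBT=QB$. Part (c) follows from $gn_{-t}=n_{-t}(n_tgn_{-t})$.

For (d), Lemma \ref{lem:linear} gives $gn_{-t}\in Q\hat\Phi(\hat\sA_tz)$ as long as $\|\hat\sA_tz\|<r_1$. If also $|t|<L$, this element lies in $QB$, so $\|\hat\sA_tz\|<r_1/2$. The claim follows by continuity in $t$.
\end{proof}

\section{Orbit divergence estimates}\label{sec:div}

We use two classical facts about a polynomial $P$ of degree at most $n$. If $\|P\|\le M$ on $[-L,L]$, then its $i$-th coefficient is $O(ML^{-i})$. Consequently, for $L\ge1$,
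\begin{equation}\label{eq:growth}
\|P(t)\|=O(ML^{n\eta})\qquad\text{for }|t|\le2L^{1+\eta}.
\end{equation}
If $P\neq0$ is real valued and $I$ is a bounded interval, the Remez inequality states that
\begin{equation}\label{eq:remez}
\big|\{t\in I:\ |P(t)|\le\theta\sup_I|P|\}\big|\le4\theta^{1/n}|I| .
\end{equation}

\begin{lemma}\label{lem:renorm}
Let a triple $\{E,H,F\}$ act on a finite dimensional normed space, and let $Y^0$ denote the component of a vector $Y$ in the trivial isotypic part. If $\|e^{tE}Y\|\le M$ for $|t|\le L$, and $1\le L\le\lambda\le L^{3/2}$, then
\[
\lambda^{-H/2}Y=Y^0+O(ML^{-1/4}).
\]
\end{lemma}
\begin{proof}
In an irreducible summand choose a basis $v_0,\dots,v_m$ with $Ev_i=v_{i-1}$ and $Hv_i=(m-2i)v_i$, and let $y_i$ be the coordinates of $Y$. The $v_0$-coordinate of $e^{tE}Y$ is $\sum y_it^i/i!$, so $y_i=O(ML^{-i})$. The operator $\lambda^{-H/2}$ multiplies $y_i$ by $\lambda^{i-m/2}$, and $L^{-i}\lambda^{i-m/2}\le L^{-m}\lambda^{m/2}\le L^{-m/4}$.
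\end{proof}

The next lemma says that, at a typical point, a short lattice element which almost fixes a vector almost fixes all its translates. It uses only the discreteness of $\rho(\Gamma)$, so it applies to $\bar\rho$ as well. Compare the estimates of exceptional sets in \cite{LW}.

\begin{lemma}\label{lem:conj}
Let $\pi$ be an algebraic representation of $\hat G$, let $w$ be a vector, and let $W_w$ be the span of $\pi(\rho(G))w$. There is $\theta>0$ such that the following holds for every sequence $(a_m)$ in $G$, almost every $x$, every compact $\cK\subset G/\Gamma$, and all large $m$ with $a_mx\in\cK$. If $\gamma\in\Gamma_{a_mx}$ satisfies
\[
\|\gamma^{\pm1}\|\le e^{\theta m}\quad\text{and}\quad\|\pi(\gamma)w-w\|\le e^{-m/10},
\]
then $\|(\pi(\gamma)-1)|_{W_w}\|\le e^{-m/20}$. If moreover $\|\gamma^{\pm1}\|$ is bounded by a constant independent of $m$, then $\pi(\gamma)$ is the identity on $W_w$ for large $m$.
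\end{lemma}
\begin{proof}
For $\xi\in W_w^*$ put $f_\xi(g)=\xi(\pi(\rho(g))^{-1}w)$. The map $\xi\mapsto f_\xi$ is injective. Its image is a finite dimensional space of real analytic functions on $G$, invariant under right translations. The functions in such a space satisfy a uniform power bound for sublevel sets near any given point \cite[Proposition 3.4]{KM}. By translation, there is $\nu>0$ such that for every compact $\Omega\subset G$,
\begin{equation}\label{eq:good}
m_G\{g\in\Omega:\ |f_\xi(g)|\le\ve\|\xi\|\}\le C_\Omega\,\ve^\nu\qquad(\xi\ne0,\ \ve>0).
\end{equation}

Choose $\Omega$ which projects onto a set containing $\cK$. Suppose that the first conclusion fails at a point $g\Gamma$, with $g\in\Omega$, for some $\gamma=\rho(g)\gamma_0\rho(g)^{-1}$, $\gamma_0\in\rho(\Gamma)$. Then $\|\gamma_0^{\pm1}\|=O(e^{\theta m})$ and
\[
\|(\pi(\gamma_0)-1)|_{W_w}\|\ge C^{-1}e^{-m/20},\qquad
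\|(\pi(\gamma_0)-1)\pi(\rho(g))^{-1}w\|\le Ce^{-m/10}.
\]
Apply \eqref{eq:good} to the largest row of $(\pi(\gamma_0)-1)|_{W_w}$. It shows that for fixed $\gamma_0$ such $g$ have measure $O(e^{-\nu m/20})$.

By discreteness, the elements of $\rho(\Gamma)$ with $\|\gamma_0^{\pm1}\|\le M$ are $c/M$-separated matrices, for some $c>0$. So there are $O(M^{2n^2})$ of them. With $\theta=\nu/(80n^2)$, the bad points of $\cK$ have total measure $O(e^{-\nu m/40})$. Since $a_m$ preserves $\mu$, the first conclusion follows from the Borel--Cantelli lemma, applied to a countable exhaustion by compact sets. If $\gamma^{\pm1}$ is bounded, then $\gamma_0$ ranges over a fixed finite set, which gives the second.
\end{proof}

\section{Proof of Theorem \ref{main}(ii)}\label{sec:main}

The proof rests on two statements. The first says that two nearby orbits which stay together for time $L$ cannot do so again before time $L^{1+\eta}$, unless the second approach is already visible in $\hat G$.

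\begin{proposition}\label{prop:noreturn}
There is $\eta>0$ such that almost every $x$ has the following property for some $L_0$. Let $L\ge L_0$ and $|s|,|t|\le L^{1+\eta}$. Let $g,g'\in G$ be such that $\rho(g)$ and $\rho(g')$ lie in $B$ and have splitting times at least $L$. Then
\[
u_sgx=g'u_tx\quad\Longrightarrow\quad\rho(u_sg)=\rho(g'u_t).
\]
\end{proposition}

We call such a point \emph{$L_0$-good}. The set of $L_0$-good points is $\mu$-measurable, because its complement is the projection of a Borel set. Its measure tends to $1$ as $L_0\to\infty$.

The second statement sharpens \cite[Theorem 6.1]{KVW}, where the block has length $R^{1-\delta}$.

\begin{theorem}\label{thm:block}
There are a finite partition $\cP$, a set $D$ with $\mu(D)>1/2$, and an integer $p$ such that the following holds for all large $R$ and all $y$. If $x\in D\cap B_R(y,1/10,\cP)$, then
\[
u_sy=\Phi(z)u_{t_i}x
\]
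for some $|s|\le5R$, some $z\in\Kak(R/2p,r_0)$, and one of the $p$ times $t_i=(i-\frac12)R/p$, $1\le i\le p$.
\end{theorem}

\noindent\textbf{Outline of the proof.} Both bounds say that a ball $B_R$ is, in measure, a Kakutani--Bowen ball pushed along the flow for a time of order $R$. By Lemma \ref{lem:vol}, such a set has measure of order $R\cdot R^{-\kappa-1}$. The lower bound needs only an inclusion and no injectivity, so the cusp plays no role in it. For the upper bound, Proposition \ref{prop:noreturn} shows that the pushed ball does not overlap itself.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
\textbf{Lower bound.} Take $\cP$, $D$ and $p$ from Theorem \ref{thm:block}. The set
\[
\Omega=\{u_s\Phi(z):\ |s|\le5R,\ z\in\Kak(R/2p,r_0)\}
\]
has Haar measure $O(R^{-\kappa})$ by Lemma \ref{lem:vol}, and so does $\Omega^{-1}$. By Theorem \ref{thm:block},
\[
D\cap B_R(y,1/10,\cP)\subset\bigcup_{i=1}^pu_{-t_i}\Omega^{-1}y .
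\]
So this intersection has measure $O(R^{-\kappa})$, uniformly in $y$. For $\ve\le1/10$, any set of measure greater than $1-\ve$ meets $D$ in measure at least $2/5$. Hence $K_R(\ve,\cP)\ge cR^\kappa$ for some $c>0$.

\medskip\noindent\textbf{Upper bound.} Fix any $\cP$ and $\ve\in(0,1)$. Choose a compact subset of each atom so that their union $\mathcal C$ has measure greater than $1-\ve/10$. Points of $\mathcal C$ in different atoms are then at distance at least some $\delta>0$. By Proposition \ref{prop:noreturn} and the ergodic theorem, there are $L_0$ and a compact set $D$ of $L_0$-good points such that $\mu(D)>1-\ve$ and
\[
|\{t\in[0,R]:u_tx\notin\mathcal C\}|<\ve R/10\qquad(x\in D,\ R\ge L_0).
\]
Let $r>0$ be small in terms of $\ve$, $\delta$ and $D$. For $R\ge\max(L_0,1)$ put
\[
\cT=\{u_s\Phi(z):\ |s|\le rR,\ z\in\Kak(2R,r)\}.
\]

\noindent\textbf{Claim A.} If $x,x'\in D$ and $\cT x\cap\cT x'\ne\emptyset$, then $x'\in B_R(x,\ve,\cP)$.

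\noindent\textbf{Claim B.} There is $c>0$ such that $\mu(\cT x)\ge cR^{-\kappa}$ for all $x\in D$.

\medskip
Take a maximal family of points $x_i\in D$ for which the sets $\cT x_i$ are disjoint. It has at most $c^{-1}R^\kappa$ elements by Claim B, and the balls $B_R(x_i,\ve,\cP)$ cover $D$ by Claim A. So it remains to prove the claims.

\medskip\noindent\emph{Proof of Claim A.} Let $u_s\Phi(z)x=u_{s'}\Phi(z')x'$. On $[-2R,2R]$ both $\psi_z$ and $\psi_{z'}$ have derivative $1+O(r)$. So the equation
\[
\psi_{z'}(h(t))-s'=\psi_z(t)-s
\]
defines an increasing smooth function $h$ on $[0,R]$, with $h'=1+O(r)$ and $h(t)=t+O(rR)$. By Lemma \ref{lem:linear},
\[
\Phi(\sA_tz)u_tx=\Phi(\sA_{h(t)}z')u_{h(t)}x'.
\]
Hence $\dist(u_tx,u_{h(t)}x')=O(r)<\delta$. Restrict $h$ to those $t$ for which $h(t)\in[0,R]$ and both points lie in $\mathcal C$. For small $r$ this removes less than $\ve R/3$, and the restriction is an $(\ve/2,\cP)$-matching.

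\medskip\noindent\emph{Proof of Claim B.} By Lemma \ref{lem:vol}, it suffices to show that $(s,z)\mapsto u_s\Phi(z)x$ is injective on the parameter set of $\cT$. Suppose that $u_{s-s'}\Phi(z)x=\Phi(z')x$. For $|t|\le2R$ we have $\rho(\Phi(\sA_tz))\in B$. So Lemmas \ref{lem:linear} and \ref{lem:split}(b) give $\Sp(\rho(\Phi(z)))\ge R$, and the same holds for $z'$.

Proposition \ref{prop:noreturn}, with $L=R$ and $t=0$, now shows that $\rho(u_{s-s'})=\rho(\Phi(z')\Phi(z)^{-1})$. This element is within $O(r)$ of $1$, so $s-s'=O(r)$ by \eqref{eq:coords}. Thus $u_{s-s'}\Phi(z)$ and $\Phi(z')$ are both within $O(r)$ of the identity, and they move $x$ to the same point. Since $D$ is compact and $r$ is small, they are equal. Hence $(s,z)=(s',z')$.
\end{proof}

\section{Proofs of Theorem \ref{thm:block} and Proposition \ref{prop:noreturn}}\label{sec:tech}

\subsection{Proof of Theorem \ref{thm:block}}

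\noindent\textbf{Outline of the proof.} In a window of length $L^{1+\eta}$, all matched pairs with splitting time about $L$ continue one another in $\hat G$. So they lie near the $d$ endpoints of a single set $\cI(g)$. Summing over dyadic $L$ shows that most pairs have splitting time of order $R$. These pairs also continue one another, which determines the matching function up to a small error. The Remez inequality then produces one long block in $G$.

\medskip
Fix a compact set $\cK$ with $\mu(\cK)>0.99$. By the maximal ergodic theorem, applied in both directions of time, the points $x$ such that
\begin{equation}\label{eq:maximal}
|\{t\in I:u_tx\in\cK\}|\ge|I|/2\qquad\text{for every bounded interval }I\ni0
\end{equation}
have measure at least $0.96$. Choose $L_0$ and a compact set $D_0\subset\cK$, with $\mu(D_0)>0.9$, whose points are $L_0$-good and satisfy \eqref{eq:maximal}. By the ergodic theorem there is a set $D$ with $\mu(D)>1/2$ such that, for all large $R$, every $x\in D$ spends time at least $0.9R$ in $D_0$ during $[0,R]$.

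Fix $r\le r_0$ such that $g\mapsto gx$ is injective on
\[
\mathcal O=\{u_c\Phi(z):\ c^2+\|z\|^2<r^2\}
\]
for all $x\in\cK$. Put $p=80d$. Let $L_1\ge L_0$ be a power of $2$ such that $8d\sum L^{-\eta}\le1/10$, where the sum is over the powers of two $L\ge L_1$.

Let $\delta>0$ be small. The constants $C$ below do not depend on $\delta$. Let $\cP$ consist of the complement of $D_0$ and of finitely many pieces of $D_0$ of diameter less than $\delta$.

Let $x\in D\cap B_R(y,1/10,\cP)$. Inverting the matching and keeping the times at which $u_tx\in D_0$, we obtain a set $A_0\subset[0,R]$ with $|A_0|\ge0.8R$ and an increasing map $h:A_0\to[0,R]$ such that
\[
u_tx\in D_0,\qquad u_{h(t)}y=g_tu_tx,\qquad\dist(g_t,e)<\delta\qquad(t\in A_0).
\]
Write $\Sp_t=\Sp(\rho(g_t))$. By Lemma \ref{lem:split}(c), for small $\delta$ we have $\rho(g_t)\in B$ and $\Sp_t\ge L_1$.

For $t,t'\in A_0$ we have $u_{h(t')-h(t)}g_t(u_tx)=g_{t'}u_{t'-t}(u_tx)$. We apply Proposition \ref{prop:noreturn} at the point $u_tx$. If $L\ge L_0$, if $\Sp_t,\Sp_{t'}\ge L$, and if $|t'-t|$ and $|h(t')-h(t)|$ are at most $L^{1+\eta}$, it gives
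\begin{equation}\label{eq:continue}
\rho(g_{t'})=\rho(u_{h(t')-h(t)})\,\rho(g_t)\,\rho(u_{-(t'-t)}).
\end{equation}

\medskip\noindent\textbf{Step 1: most splitting times are long.} Let $L\ge L_1$ be a power of $2$. Cut $[0,2R]$ into at most $2RL^{-1-\eta}+1$ windows of length at most $L^{1+\eta}$. Consider the times $t\in A_0$ for which $L\le\Sp_t<2L$ and $t+h(t)$ lies in a given window.

Since $h$ is increasing, any two such times $t,t'$ satisfy \eqref{eq:continue}. Fix $t$. By Lemma \ref{lem:split}(b), we have $\cI(\rho(g_{t'}))=\cI(\rho(g_t))-(t'-t)$. Since $0<\Sp_{t'}<2L$, the number $t'-t$ lies within $2L$ of one of the at most $d$ boundary points of $\cI(\rho(g_t))$. So the times in question have measure at most $4dL$. Summing over the windows and over $L_1\le L<R/p$, we get
\[
|\{t\in A_0:\ \Sp_t<R/p\}|\le\sum_L\big(8dRL^{-\eta}+4dL\big)\le\frac R{10}+\frac{8dR}{p}=\frac R5 .
\]
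Divide $[0,R]$ into $p$ equal closed intervals. One of them, say $I$ with midpoint $t_i$, contains a set $A_1\subset A_0$ such that $|A_1|\ge0.6|I|$ and $\Sp_t\ge R/p$ on $A_1$.

\medskip\noindent\textbf{Step 2: the matching function is almost M\"obius.} Fix $t_0\in A_1$ and write $\rho(g_{t_0})=kn_c\hat\Phi(\hat z)$, so that $|c|\le C\delta$. By Lemma \ref{lem:split}(d), we have $\|\hat\sA_{t-t_0}\hat z\|\le r_1/2$ for $t\in I$. Define
\[
\psi(t)=h(t_0)+\psi_{\hat z}(t-t_0)\qquad(t\in I).
\]
This is a quotient of two affine functions whose denominator takes values in $[1/2,3/2]$. Also $|\psi|\le4R$.

For large $R$ we have $R\le(R/p)^{1+\eta}$, so \eqref{eq:continue} holds for $t_0$ and every $t\in A_1$. Together with Lemma \ref{lem:linear}, it gives
\[
k_{t-t_0}^{-1}\,\rho(g_t)\,k_{t-t_0}\in T\,n_{c+h(t)-\psi(t)}\,\hat\Phi(\hat\sA_{t-t_0}\hat z).
\]
The left side is within $C\delta$ of $1$. By \eqref{eq:coords} and the uniqueness of the coordinates,
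\begin{equation}\label{eq:mobius}
|h(t)-\psi(t)|\le C\delta\qquad(t\in A_1).
\end{equation}

\medskip\noindent\textbf{Step 3: one block in $G$.} Let $\tilde x,\tilde y\in G$ be lifts of $x,y$. For $\gamma\in\Gamma$ put
\[
g_\gamma(t)=u_{\psi(t)}\,\tilde y\gamma\tilde x^{-1}u_{-t}\qquad(t\in I).
\]
These are exactly the elements which carry $u_tx$ to $u_{\psi(t)}y$. By \eqref{eq:mobius}, for each $t\in A_1$ there is $\gamma$ with $\dist(g_\gamma(t),e)\le C\delta$. Let $I'$ be the component of $\{t'\in I:g_\gamma(t')\in\mathcal O\}$ containing $t$. We call the pairs $(\gamma,I')$ obtained in this way \emph{blocks}.

A time $t$ with $u_tx\in\cK$ lies in at most one block, by the choice of $\mathcal O$. Every block contains a time of $A_1$, so by \eqref{eq:maximal} at least half of it consists of such times. Hence
\begin{equation}\label{eq:sum}
\sum_{\text{blocks}}|I'|\le2|I| .
\end{equation}

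On a block write $g_\gamma(t)=u_{c(t)}\Phi(z(t))$. Fix $t_*\in I'$ and put $z=z(t_*)$. By Lemma \ref{lem:linear} and continuity,
\[
z(t)=\sA_{t-t_*}z,\qquad c(t)=c(t_*)+\psi(t)-\psi(t_*)-\psi_z(t-t_*)\qquad(t\in I').
\]
The affine denominators of $\psi$ and $\psi_z$ both take values in $[1/2,3/2]$ on $I'$. So $f(t)=c(t)^2+\|z(t)\|^2$ is comparable on $I'$, with absolute constants, to a polynomial of degree at most some $n_0$ depending only on $\dim G$.

If $I'\ne I$, then $f$ tends to $r^2$ at an endpoint of $I'$. In that case \eqref{eq:remez} shows that the times in $I'$ with $\dist(g_\gamma(t),e)\le C\delta$ have measure at most $C(\delta/r)^{2/n_0}|I'|$. If this were so for all blocks, \eqref{eq:sum} would give
\[
0.6|I|\le|A_1|\le2C(\delta/r)^{2/n_0}|I|,
\]
which is false for small $\delta$. So some block has $I'=I$. For this block take $t_*=t_i$. Then $z\in\Kak(R/2p,r)$ and $u_{\psi(t_i)-c(t_i)}y=\Phi(z)u_{t_i}x$, as required. \qed

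\subsection{Proof of Proposition \ref{prop:noreturn}}\label{sec:noreturn}

\noindent\textbf{Outline of the proof.} A return produces an element $\gamma\in\Gamma_x$, and we must show that $\gamma=1$. If $\hat U$ belongs to a triple, then after renormalization $\gamma$ is short and almost normalizes the triple. Lemma \ref{lem:conj} then forces it to be trivial. If there is no triple, we renormalize only in $\bar G$ and obtain $\bar\gamma=1$. This shows that $\gamma$ was short to begin with. It almost commutes with $\hat U$, and Lemma \ref{lem:conj} together with \eqref{eq:liouville} finishes the proof.

\medskip
In this proof the constants $C$ in exponents depend only on $\rho$ and $U$, and $\eta$ is small in terms of them and of the numbers $\theta$ from Lemma \ref{lem:conj}. Implied constants may depend on $x$, and $L$ is large in terms of $x$.

Let $\gamma=\rho(g^{-1}u_{-s}g'u_t)\in\Gamma_x$. By \eqref{eq:coords} we can write $\rho(g)=k\sigma_1e^Y$, where $\sigma_1=n_c\hat\Phi(\alpha,\beta,0)$. In the same way $\rho(g')=k'\sigma_2e^{Y'}$, with parameters $c',\alpha',\beta'$. Lemma \ref{lem:split}(d) shows that $\alpha,\alpha'=O(1/L)$, and that $\Ad(n_\tau)Y$ and $\Ad(n_\tau)Y'$ are bounded for $|\tau|\le L$. Since $T$ centralizes $\hat{\mf h}$,
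\begin{equation}\label{eq:gamma}
\gamma=e^{Y_1}k''\sigma e^{Y_2},\qquad \sigma=\sigma_1^{-1}n_{-s}\sigma_2n_t,
\end{equation}
where $k''\in T$, $Y_1=-Y$ and $Y_2=\Ad(\rho(u_{-t}))Y'$. Apply \eqref{eq:growth} to the polynomials $\tau\mapsto\Ad(n_\tau)Y'$ and $\tau\mapsto n_\tau e^{\pm Y'}n_{-\tau}$. For $i=1,2$ this gives
\begin{equation}\label{eq:Yi}
\|\Ad(n_\tau)Y_i\|+\|n_\tau e^{\pm Y_i}n_{-\tau}\|=O(L^{C\eta})\qquad(|\tau|\le L).
\end{equation}

We will renormalize by $a_m=\exp(-mH_0/2)$, for a fixed $H_0\in\mf g$ chosen in each case. By Birkhoff's theorem, for almost every $x$ there is a compact set $\cK\ni x$ such that $\{m\ge1:a_mx\in\cK\}$ has a positive density. This does not require ergodicity of $a_1$. For large $L$, this set of integers meets both of the intervals
\[
[\log L,\ (1+\eta)\log L]\qquad\text{and}\qquad[\tfrac54\log L,\ \tfrac32\log L].
\]

\medskip\noindent\textbf{Case I: $\hat\ell=3$.} Here $\hat{\mf h}$ is spanned by a triple $\{\hat U,\hat X,\hat V\}$, and $\hat{\mf h}\subset[\hat{\mf g},\hat{\mf g}]\subset\rho(\mf g)$. Choose $H_0$ with $\rho(H_0)=\hat X$. Let $\pi=\bigwedge^3\Ad$ and $w=\hat U\wedge\hat X\wedge\hat V$. Let $M$ be the kernel of the action of $\hat G$ on $W_w$. It is a closed normal subgroup which normalizes $\hat{\mf h}$. We claim that
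\begin{equation}\label{eq:core}
\hat{\mf h}\cap\Lie(M)=0,\qquad\text{and $M$ centralizes $\hat{\mf j}$.}
\end{equation}
Suppose that the intersection is nonzero. Then the ideal $\Lie(M)$ contains $\hat{\mf h}$, and hence $\hat{\mf j}$. By complete reducibility,
\[
[\hat{\mf h},\hat{\mf g}]=[\hat{\mf h},[\hat{\mf h},\hat{\mf g}]]\subset[\hat{\mf h},\hat{\mf j}]\subset\hat{\mf h}.
\]
So $\hat{\mf j}=\hat{\mf h}$, contrary to Proposition \ref{prop:model}(b). Now for $b\in M$ and $Z\in\hat{\mf h}$ we have $\Ad(b)Z-Z\in\hat{\mf h}\cap\Lie(M)=0$. Being normal, $M$ centralizes all conjugates of $\hat{\mf h}$. This proves \eqref{eq:core}.

Choose $m\in[\log L,(1+\eta)\log L]$ with $a_mx\in\cK$. Let $\gamma'\in\Gamma_{a_mx}$ and $\sigma'$ be the conjugates of $\gamma$ and $\sigma$ by $\rho(a_m)$. This conjugation divides $\hat U$ by $e^m$ and multiplies $\hat V$ by $e^m$. So $\sigma'$ is the image of an element of $SL(2,\R)$ of norm $O(L^{C\eta})$. By Lemma \ref{lem:renorm} and \eqref{eq:Yi},
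\[
\Ad(\rho(a_m))Y_i=Y_i^0+O(L^{-1/4+C\eta}),
\]
where $Y_i^0$ commutes with $\hat{\mf h}$. The vectors $Y_i^0$ are bounded, because $Y_1^0=-Y^0$ and $Y_2^0=\Ad(k_{-t})(Y')^0$. Hence
\[
\gamma'=b\,\sigma'\big(1+O(L^{-1/4+C\eta})\big),\qquad b=e^{Y_1^0}k''e^{Y_2^0},
\]
where $b^{\pm1}$ is bounded and centralizes $\hat{\mf h}$.

Both $b$ and $\sigma'$ fix $w$. Therefore $\|\gamma'^{\pm1}\|=O(L^{C\eta})$ and $\|\pi(\gamma')w-w\|=O(L^{-1/4+C\eta})$. By Lemma \ref{lem:conj}, $\pi(\gamma')$ is bounded on $W_w$, and hence so is $\pi(\sigma')$. By \eqref{eq:core}, the representation of $SL(2,\R)$ on $W_w$ is nontrivial, and so it is a proper map. It follows that $\sigma'^{\pm1}$ is bounded, and so is $\gamma'^{\pm1}$. The last assertion of Lemma \ref{lem:conj} gives $\gamma'\in M$. Then $\gamma'=1$ by \eqref{eq:core} and Proposition \ref{prop:model}(a).

\medskip\noindent\textbf{Case II: $\hat\ell\le2$.} Now
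\[
\sigma=n_v\exp(\zeta\hat X),\qquad v=O(L^{1+\eta}),\qquad\zeta=O(1),
\]
where the second factor is absent, and $\zeta=0$, if $\hat\ell=1$. By Proposition \ref{prop:model}(c), we have $\bar{\mf g}=\mf e\oplus\mf e'$ as a sum of ideals, and $\mf e=\mf j$. The centralizer of $E$ in $\mf e$ is $\R E$. So $\bar T$ centralizes $\mf e$, and if $\hat\ell=2$, the block of $\hat X$ lies in $H+\R E+\mf e'$.

Take $H_0=H$, and choose $m\in[\frac54\log L,\frac32\log L]$ with $a_mx\in\cK$. Conjugate the $\bar\rho$-block of \eqref{eq:gamma} by $\bar\rho(a_m)$. The factor $\exp(vE)$ becomes $1+O(L^{-1/4+\eta})$, and the $\R E$-component of the block of $\hat X$ becomes $O(1/L)$. The two outer factors are handled by Lemma \ref{lem:renorm}, as in Case I. We obtain
\[
\bar\rho(a_m)\,\bar\gamma\,\bar\rho(a_m)^{-1}=b+O(L^{-1/4+C\eta}),
\]
where $b^{\pm1}$ is bounded and $\Ad(b)H=H$. Apply Lemma \ref{lem:conj} to $\bar\rho$, with $\pi=\Ad$ and $w=H$, so that $W_w=\mf j$. It shows that $\bar\gamma$ centralizes $\mf j$. By Lemma \ref{lem:dense}, $\bar\gamma=1$.

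Solve the $\bar\rho$-block of \eqref{eq:gamma} for $\exp(vE)$. By \eqref{eq:Yi} its norm is $O(L^{C\eta})$, so $v=O(L^{C\eta})$. Therefore
\[
\|\gamma^{\pm1}\|=O(L^{C\eta}).
\]
The commutator $[\hat U,e^{Y_i}]$ is the linear coefficient of the polynomial $n_\tau e^{Y_i}n_{-\tau}$, so it is $O(L^{-1+C\eta})$ by \eqref{eq:Yi}. Since $\Ad(k''\sigma)\hat U=e^{2\zeta}\hat U$, we get
\[
\Ad(\gamma)\hat U=e^{2\zeta}\hat U+O(L^{-1+C\eta}).
\]
The $\bar\rho$-block of the left side is $E\ne0$. Hence $e^{2\zeta}=1+O(L^{-1+C\eta})$, and $\Ad(\gamma)\hat U=\hat U+O(L^{-1+C\eta})$.

Apply Lemma \ref{lem:conj} once more, now to $\rho$ and the constant sequence $e$, with $m=\lceil\log L\rceil$, $\pi=\Ad$ and $w=\hat U$. It gives $\|(\Ad\gamma-1)|_{\hat{\mf j}}\|\le L^{-1/20}$. The group $\Gamma_x$ is a fixed conjugate of $\rho(\Gamma)$, and $\|\gamma\|=O(L^{C\eta})$. For small $\eta$ and large $L$, this contradicts \eqref{eq:liouville} unless $\gamma=1$. \qed

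\section{Torus fibers and standard flows}\label{sec:lat}

\subsection{Proof of Proposition \ref{prop:model}}\label{sec:model}

If $\mf e\ne\mf j$, take $\rho=\bar\rho$. Then $\hat U=E$, and $\hat{\mf j}=\mf j$ strictly contains $\mf e$. So (b) holds and (c) is vacuous. Part (a) follows from Theorem \ref{thm:lattices}(a) and Lemma \ref{lem:dense}.

Suppose now that $\mf e=\mf j$. By Lemma \ref{lem:GR}, $\mf e$ is not an ideal of $\mf g$. Passing to $G'$, we may assume that $G_c$ is trivial. Superscripts will denote subspaces of fixed vectors.

\medskip\noindent\textbf{The fiber.} By Theorem \ref{thm:lattices}(b), the image $\Lambda_0$ of $\Gamma\cap N$ in the vector space $W_0=N/[N,N]$ is a lattice. Let $W_1$ be the span of $\Lambda_0\cap W_0^J$. We claim that $W_1=W_0^S$.

The group $JN\Gamma$ preserves $W_1$ and acts on it through a discrete group. The same is then true of its closure, which contains the connected group $S$. So $W_1\subset W_0^S$. Conversely, $W_0^S\subset W_0^{[\Gamma,\Gamma]}$, because $[G,G]\subset SN$. The space $W_0^{[\Gamma,\Gamma]}$ is rational, and $\Gamma$ acts on it through an abelian group. By Borel density the perfect group $J$ acts trivially on it. So it lies in $W_1$, which proves the claim.

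Thus $W_1$ is rational and $G$-invariant. Let $W=W_0/W_1$, and let $\Lambda$ be the image of $\Lambda_0$. By complete reducibility,
\begin{equation}\label{eq:fiber}
W^S=0\qquad\text{and}\qquad\Lambda\cap W^J=0 .
\end{equation}
A simple factor of $S$ which acts trivially on $W$ acts trivially on $W_0$, hence on $N$ and on the radical. It is then normal in $G$. So $J$ and all compact simple factors of $S$ act nontrivially on $W$.

Divide $G$ by the preimage of $W_1$ in $N$, obtaining a group $G_1$ with a lattice $\Gamma_1$ such that $\Gamma_1\cap W=\Lambda$. Since $W^S=0$, the centralizer of $\mf s$ in the radical of $\Lie(G_1)$ is an abelian complement to $W$ in that radical. Therefore $G_1=(S\times Z)\ltimes W$ with $Z$ abelian. This group acts on $W$ by affine maps, and hence linearly on $W\oplus\R$. Let $\rho$ be the direct sum of $\bar\rho$ and this representation. Then $\rho(U)$ has imaginary spectrum, because $W$ and $\bar{\mf g}$ are subquotients of $\mf g$. We write $\gamma_W\in GL(\Lambda)$ for the linear part of $\gamma\in\Gamma_1$.

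\medskip\noindent\textbf{Discreteness.} Put
\[
\Lambda'=\{w\in W:\ (1-\delta_W)w\in\Lambda\text{ for all }\delta\in\Gamma_1\}.
\]
This is a closed subgroup containing $\Lambda$, with identity component $W^\Gamma$. The subspace $W^\Gamma$ is rational and, by Borel density, fixed by $J$. So it is zero by \eqref{eq:fiber}, and $\Lambda$ has finite index in $\Lambda'$.

Let $\gamma=wb\in\Gamma_1$, with $w\in W$ and $b\in S\times Z$, and suppose that $\bar\gamma=1$ and $\gamma_W=1$. Then $b$ lies in the kernel of $S\times Z\to\bar G\times GL(W)$. This normal subgroup contains no simple factor of $S$, so it centralizes $S$. Hence $b$ is central in $G_1$, and
\[
[\gamma,\delta]=(1-\delta_W)w\in\Gamma_1\cap W=\Lambda\qquad(\delta\in\Gamma_1).
\]
So $\rho(\gamma)$ is the translation by an element of $\Lambda'$. Since $\bar\Gamma$ and $GL(\Lambda)$ are discrete, so is $\rho(\Gamma)$.

\medskip\noindent\textbf{The ideal $\hat{\mf j}$.} Let $P$ be the projection of $W$ onto $[\mf e,W]\neq0$ along $W^J$. It commutes with $S\times Z$. The preimage in $\mf g$ of $[\hat{\mf g},\hat{\mf j}]\subset\rho(\mf g)$ is an ideal which contains $\mf e$ modulo the radical. As $\mf e$ is simple, this ideal contains $\mf e$. It follows that
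\[
\hat{\mf j}\supset\rho(\mf e)\oplus PW,
\]
which proves (b).

\medskip\noindent\textbf{A Liouville inequality.} We claim that
\begin{equation}\label{eq:Plambda}
\|P\lambda\|\ge C^{-1}\|\lambda\|^{-C}\qquad(\lambda\in\Lambda'\setminus\{0\}).
\end{equation}
It is enough to treat $\lambda\in\Lambda$. Fix finitely many elements of $\Gamma_1$ whose linear parts span the same matrix algebra as those of $\Gamma_1$. Among the images of $\lambda$ under these elements, choose a basis $\lambda_1,\dots,\lambda_q$ of the span of $\Gamma_1\lambda$. This span is $J$-invariant by Borel density, hence $P$-invariant, and $P\lambda\neq0$ by \eqref{eq:fiber}. So the vectors $(1-P)\lambda_i$ are linearly dependent. On the other hand, $\lambda_1\wedge\dots\wedge\lambda_q$ is a nonzero integer vector. Expanding $\lambda_i=P\lambda_i+(1-P)\lambda_i$, we find
\[
C^{-1}\le\|\lambda_1\wedge\dots\wedge\lambda_q\|\le C\|P\lambda\|\,\|\lambda\|^{q-1},
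\]
which gives \eqref{eq:Plambda}.

Now let $\gamma\in\rho(\Gamma)\setminus\{1\}$ satisfy $\bar\gamma=1$. If $\gamma_W\ne1$, some vector $\lambda$ of a fixed basis of $\Lambda$ has $(\gamma_W-1)\lambda\ne0$. Then $(\Ad\gamma-1)P\lambda=P(\gamma_W-1)\lambda$, and \eqref{eq:liouville} follows from \eqref{eq:Plambda}. If $\gamma_W=1$, then $\gamma$ is the translation by some $w\in\Lambda'\setminus\{0\}$. In this case $(\Ad\gamma-1)\rho(Y)=-Yw$ for $Y\in\mf e$. The maximum of $\|Yw\|$ over the unit ball of $\mf e$ is comparable to $\|Pw\|$, so \eqref{eq:liouville} follows again. This proves (c).

Finally, if $\gamma\in\rho(\Gamma)$ centralizes $\hat{\mf j}$, then $\bar\gamma=1$ by Lemma \ref{lem:dense}. The inequality \eqref{eq:liouville}, which we proved for every value of $\hat\ell$, then gives $\gamma=1$. This completes (a). \qed

\subsection{Proof of Theorem \ref{main}(i)}

Assume that $GR(E)\le3$. By Lemma \ref{lem:GR}, $J$ centralizes $N$. The flow is aperiodic, since it is ergodic and $\dim G\ge2$. By Theorem \ref{thm:closure}, it suffices to show that $\bar G/\bar\Gamma$ is a point or carries a standard flow, and that $G/\Gamma$ is a distal extension of it.

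\medskip\noindent\textbf{The base.} If $E=0$, then $\bar\Gamma$ is both discrete and dense by Lemma \ref{lem:dense}, so $\bar G$ is trivial. Otherwise $\bar J\cong PSL(2,\R)$ is normal in $\bar G$ and $\bar J\bar\Gamma$ is dense, so $\bar J$ acts ergodically. The flow $\exp(tE)$ is then mixing by the Howe--Moore theorem, and standard by Theorem \ref{thm:KVW}.

Write $\bar\rho(u_t)=\exp(tE)k_t$, where $(k_t)$ is dense in a compact torus $T$ commuting with $E$. The product flow $(y,k)\mapsto(\exp(tE)y,k_tk)$ on $\bar G/\bar\Gamma\times T$ is an ergodic compact extension of a standard flow, so it is standard. The map $(y,k)\mapsto ky$ carries it onto the flow $\bar\rho(u_t)$, which is therefore standard as well.

\medskip\noindent\textbf{Separating maps.} Call a continuous equivariant map \emph{separating} if there are no distinct points $x,x'$ in one fiber such that $(u_{t_n}x,u_{t_n}x')$ converges to a point of the diagonal for some sequence $(t_n)$. A composition of separating maps is separating.

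If $G/\Gamma\to\bar G/\bar\Gamma$ is separating, then it is a distal extension. To see this, let $\mathcal Y$ be the maximal distal extension of the base inside $G/\Gamma$. By the Furstenberg--Zimmer theorem \cite{Fur,Zim}, the relative product $\mu\times_{\mathcal Y}\mu$ is ergodic. It gives measure at least $\mu(O)^2>0$ to $O\times O$, for every nonempty open set $O$. So almost every pair has an orbit which accumulates on the diagonal, and hence lies on the diagonal. This means that $\mathcal Y$ is the whole system.

Let $N=N_1\supset N_2\supset\cdots$ be the lower central series of $N$, which is also the nilradical of $G'$. By Theorem \ref{thm:lattices}, our map factors as
\[
G/\Gamma\to G'/\Gamma'\to\cdots\to G'/N_{i+1}\Gamma'\to G'/N_i\Gamma'\to\cdots\to G'/N\Gamma'\to\bar G/\bar\Gamma .
\]
We check that each arrow is separating.

For the first and the last arrow, the fibers are locally the orbits of a normal subgroup (of $G$ or of $G'/N$) on whose Lie algebra $\Ad(u_t)$ is bounded. If two points of one fiber approach the diagonal, then $u_{t_n}x'=\exp(Y_n)u_{t_n}x$, with $Y_n\to0$ in this Lie algebra. So $x'=\exp(\Ad(u_{-t_n})Y_n)x\to x$, and $x'=x$.

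\medskip\noindent\textbf{The torus bundles.} For the remaining arrows we may assume that $G=G'$. Let $\pi$ be the action of $G$ on the vector space $W=N_i/N_{i+1}$, and let $\Lambda\subset W$ be the lattice given by $\Gamma$. Since $\pi(\Gamma)$ is discrete, the group $\Gamma\ker\pi$ is closed. It contains $JN\Gamma$, and hence $S$, by Lemma \ref{lem:dense}. So $S\subset\ker\pi$, and $\pi(G)$ is abelian.

The logarithms of the moduli of the eigenvalues therefore define a homomorphism $\chi:G\to\R^{\dim W}$ with $\chi(u_t)=0$. The group $\chi(\Gamma)$ is discrete, because there are finitely many monic integer polynomials of given degree with bounded roots. By ergodicity, the continuous invariant function $g\Gamma\mapsto\chi(g)+\chi(\Gamma)$ is constant. As $G$ is connected, $\chi=0$.

Thus all eigenvalues of $\pi(\Gamma)$ have modulus one. If $\pi(\gamma)\equiv1\pmod3$ has an eigenvalue $\omega$, then $(\omega-1)/3$ is an algebraic integer whose conjugates all have modulus less than one. So $\omega=1$, and $\pi(\Gamma)$ has a unipotent subgroup of finite index. By Kolchin's theorem, this subgroup preserves a flag of subtori of $W/\Lambda$ and acts trivially on the successive quotients. Hence no nonzero $\pi(\Gamma)$-orbit in $W/\Lambda$ accumulates at $0$.

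Now work modulo $N_{i+1}$. Let $x=g\Gamma$ and $x'=gw\Gamma$, with $w\in W$, and suppose that $(u_{t_n}x,u_{t_n}x')$ converges to a point of the diagonal. Write $u_{t_n}g=g_n\gamma_n$, where $(g_n)$ converges and $\gamma_n\in\Gamma$. Then $u_{t_n}x'=g_n(\pi(\gamma_n)w)\Gamma$, so $\pi(\gamma_n)w\to0$ in $W/\Lambda$. It follows that $w\in\Lambda$ and $x=x'$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
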